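\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Zb}{\breve{\mathbb Z}_p}
\newcommand{\p}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\fe}{\mathfrak e}
\newcommand{\sV}{\mathsf V}
\newcommand{\sF}{\mathsf F}
\newcommand{\DdR}{D_{\mathrm{dR}}}
\newcommand{\CEP}{C_{EP}^{na}(N/K,V)}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\nr}{nr}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
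\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{The equivariant local $\varepsilon$-constant formula\\ for arbitrary formal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $N/K$ be a finite Galois extension of $p$-adic fields. For a formal group of height one, the equivariant local $\varepsilon$-constant conjecture compares its points over $N$ with Galois Gauss sums. Bley and Cobbe proved it for certain weakly ramified abelian extensions. We formulate and prove an $\varepsilon$-constant formula for every commutative formal group over $\cO_K$, of any dimension and of finite or infinite height, with no hypothesis on $p$ or $N/K$. The group of points need not be cohomologically trivial, and we define its Euler characteristic through a presentation by Witt vectors. The original conjecture in height one is proved along the way, for all $N/K$.
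\end{abstract}

\section{Introduction}

The functional equation of a motivic $L$-function should exchange the equivariant Tamagawa number conjectures for a motive and for its Kummer dual. At the places above $p$ this asks for an expression of local $\varepsilon$-constants through Galois cohomology. Precise conjectures to this effect are due to Kato, Benois and Berger \cite{BB}, and Fukaya and Kato \cite{FK}.

Let $N/K$ be a finite Galois extension of $p$-adic fields with group $G$. Let $\chi^{\mathrm{nr}}$ be the unramified character of $G_{\Qp}$ that sends Frobenius to $u\in\Zp^\times$. Then $\Zp(\chi^{\mathrm{nr}})(1)$ is the Tate module of the height one formal group $\cF_u$ with logarithm $\sum_j x^{p^j}/(up)^j$. For $V=\Qp(\chi^{\mathrm{nr}})(1)$ the conjecture, denoted by $\CEP$, compares the Galois module $\cF_u(\p_N)$ and its logarithm with Galois Gauss sums.

The tame case is due to Breuning \cite{Br} and to Izychev and Venjakob \cite{IV}. Abelian extensions of $\Qp$ are treated in \cite{BB,LVZ}. Bley and Cobbe \cite[Th.~1]{BC} proved $\CEP$ when $p$ is odd, $K/\Qp$ is unramified, and $N/K$ is abelian and weakly and wildly ramified, with cyclic ramification group and inertia degree prime to $[K:\Qp]$. In \cite{BC2} they consider unramified twists of $\Zp^r(1)$ over tame extensions and over the same wild ones. Nickel \cite{Ni} has proposed an Iwasawa-theoretic approach to the general case.

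We remove the conditions on $N/K$ and also the condition on the formal group. The latter requires a new definition. In a wild extension $\cF(\p_N)$ usually has infinite projective dimension over $\Zp[G]$, as the additive group already shows, and so it has no Euler characteristic in relative $K$-theory.

Let $M$ be the group of $p$-typical Witt vectors $(x_0,x_1,\dots)$ with $x_j\in\p_N$ and $x_j\to0$. Write $\sF$ and $\sV$ for Frobenius and Verschiebung. If $\cF$ is a commutative formal group of dimension $g$ over $\cO_K$, Cartier theory gives an exact sequence
\begin{equation}\label{cartier}
0\to M^g\xrightarrow{\ \Theta\ }M^g\to\cF(\p_N)\to0,\qquad
\Theta=\sum_{j\ge0}a_j\sF^j-\sV,
\end{equation}
where the $a_j$ are $g\times g$ matrices over $W(\cO_K)$. We shall see that there is a resolution
\begin{equation}\label{resol}
0\to Y\to P\to M^g\to0
\end{equation}
in which $P$ is the $p$-adic completion of a free $\Zp[G]$-module and $Y$ is \emph{finitely generated}. Lift $\Theta$ to an endomorphism $\tilde\Theta$ of $P$ that is injective on $Y$. Then $H=P/\tilde\Theta P$ is cohomologically trivial, and it is an extension of $\cF(\p_N)$ by the finite module $Y/\tilde\Theta Y$.

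Let $\Sigma$ be the set of embeddings $N\to\Qp^c$. The logarithm of $\cF$ identifies $H\otimes\Qp^c$ with $N^g\otimes\Qp^c=\Qp^c[\Sigma]^g$. We define
\[
C_{N/K}(\cF)=[H,\log_\cF,\Zp[\Sigma]^g]+\partial(\tilde\Theta\mid Y\otimes\Qp)\in K_0(\Zp[G],\Qp^c[G]).
\]
The second term compensates for the finite module that has been added. On the analytic side we put, for each irreducible character $\chi$ of $G$,
\[
\tau^\flat_\chi=\tau_{\Qp}(\Ind_{K/\Qp}\chi)\cdot\det(-qF^{-1}\mid V_\chi^I).
\]
Here $\tau_{\Qp}$ is the Galois Gauss sum, $q$ is the order of the residue field of $K$, $I$ is the inertia group and $F$ is the arithmetic Frobenius. Let $\Zb=W(\overline{\mathbb F}_p)$.

\begin{thm}\label{main}
Let $p$ be any prime and let $N/K$ be any finite Galois extension of $p$-adic fields.
\begin{itemize}
\item[(a)] For every commutative formal group $\cF$ of dimension $g$ over $\cO_K$, and for all choices made above,
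\[
C_{N/K}(\cF)=g\cdot\partial(\tau^\flat)\quad\text{in }K_0(\Zb[G],\Cp[G]).
\]
\item[(b)] Conjecture $\CEP$ holds for $V=\Qp(\chi^{\mathrm{nr}})(1)$ and every $u\in\Zp^\times$.
\end{itemize}
\end{thm}

\begin{remark}
For $\cF_u$ one can take $\Theta=u^{-1}-\sV$. When $\cF_u(\p_N)$ is cohomologically trivial, $C_{N/K}(\cF_u)$ is its usual Euler characteristic plus a term determined by $\tilde\Theta|_Y$. A comparison of (a) and (b) shows that this term accounts for the Euler factors and for the power of $u$ in the $\varepsilon$-constant. Thus (a) is the conjecture in a normalization that survives when the height jumps. It applies, for instance, to the formal group of the N\'eron model of any abelian variety over $K$.
\end{remark}

\begin{remark}
If $N/K$ is tame, then $Y$ is projective and $C_{N/K}(\cF)$ is simply the class of $\cF(\p_N)$. For the additive group, (a) is then the theorem of Fr\"ohlich and Taylor on norm resolvents and Galois Gauss sums \cite{Fr}. So (a) also extends that theorem to wild extensions.
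\end{remark}

The passage from (b) to (a) uses a version of the conjecture in which $u^{-1}$ is a variable $v$. The ghost components $w_j$ give an embedding
\[
\ell\colon M\to N\langle v\rangle,\qquad \ell(x)=\sum_{j\ge0}p^{-j}w_j(x)v^j,
\]
under which $\sV$ becomes multiplication by $v$. The symbols $\Det$ and $\Res$ in the next statement are explained under Notation.

\begin{thm}\label{universal}
The module $M$ contains a free $\Zp\langle v\rangle[G]$-submodule $P_0$ such that $Q=M/P_0$ is finitely generated over $\Zp$. For any such $P_0$, with basis $\mathbf m$, the functions
\[
\cR_\chi(v)=\Res_\chi(\ell(\mathbf m))\big/\det(v-\sV\mid Q_\chi)
\]
satisfy $\cR\in\tau^\flat\cdot\Det(\Zb\langle v\rangle)$.
\end{thm}

Several ideas in the proofs come from earlier work. The plan of trivializing the determinant of cohomology through $D^{\psi=0}$ is Nakamura's \cite{Na}, following Colmez \cite{Co}. The comparison of different Hodge--Tate weights follows Ishida and Nakamura \cite{IN}. Gauss sums enter through Kato's reciprocity law and $p$-adic Fourier theory, much as in the Lubin--Tate $\varepsilon$-isomorphisms of \cite{MSVW}. That Witt vectors have less Galois cohomology than rings of integers was shown by Hesselholt \cite{He} and by Hogadi and Pisolkar \cite{HP}.

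\medskip\noindent\textbf{Notation.}
We put $d=[K:\Qp]$ and $q=p^f$. The coefficient field $E\subset\Qp^c$ is finite and Galois over $\Qp$, and is enlarged whenever necessary. Reciprocity maps send uniformizers to arithmetic Frobenius elements. A fixed generator of $\Zp(1)$ determines $t\in B_{\mathrm{dR}}$ and the standard additive characters $\psi_K$.

For a $\Zp[G]$-module $Q$ we put $Q_\chi=\mathrm{Hom}_G(V_\chi,Q\otimes\Qp^c)$. We fix a $\Zp[G]$-basis of $\Zp[\Sigma]$. For a $d$-tuple in $N$ or $N\langle v\rangle$, the resolvent $\Res_\chi$ is the determinant on $\chi$-components of its matrix in this basis. For a $\Zp$-algebra $R$, we denote by $\Det(R)$ the image of $K_1(R[G])$ in the centre of $R[1/p][G]$. We write $x\equiv y$ if $x/y\in\Det(\Zb)$.

\section{Determinants over $p$-adic group rings}

\begin{lemma}\label{descent}
Let $R$ be a noetherian, $p$-adically complete domain over $\Zb$ in which $pR$ is a non-zero prime, equipped with a lift of Frobenius. Let $R\to R_i$ be Frobenius-compatible maps to complete discrete valuation rings with uniformizer $p$, such that $R/p\to\prod_iR_i/p$ is injective. If a central unit $x$ of $R[1/p][G]$ maps into every $\Det(R_i)$, then $x\in\Det(R)$.
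\end{lemma}

\begin{proof}
An element of $R[1/p]$ that is integral in every $R_i$ lies in $R$.

First let $G$ be a $p$-group. Let $C_G$ be its set of conjugacy classes and put $\mathfrak a_R=\ker(R[G]\to R[G^{ab}])$. Let $\Phi$ be the Frobenius-semilinear operator on $R[C_G]$ induced by $p$-th powers. We use the theorem of Oliver and Taylor in the generality of \cite[\S3]{CPT}: the map $\mathcal L=(1-p^{-1}\Phi)\log$ is a bijection from the group of determinants of $1+\mathfrak a_R$ onto $\ker(R[C_G]\to R[G^{ab}])$.

The image of $x$ in $R[1/p][G^{ab}]$ is a unit of $R[G^{ab}]$. After dividing by the determinant of a lift, we may assume that it is $1$. Over each $R_i$, the element $x$ is then the determinant of an element of $1+\mathfrak a_{R_i}$. Hence $\mathcal L(x)$ is defined and lies in the above kernel. So $\mathcal L(x)=\mathcal L(y)$ for the determinant $y$ of an element of $1+\mathfrak a_R$. Injectivity of $\mathcal L$ over the $R_i$ gives $x=y$.

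For general $G$, the quotient of the group of central units by $\Det(R)$ is a Frobenius module over the ring of $\Zb[1/p]$-characters. By Witt--Berman induction, some integer prime to $p$ is a sum of virtual characters induced from subgroups $C\times G'$, with $C$ cyclic of order prime to $p$ and $G'$ a $p$-group. The ring $R[C\times G']$ is a product of copies of $R[G']$. So the class of $x$ has order prime to $p$.

On the other hand, the residues $\bar x_\chi\in(R/p)^\times$ depend only on the Brauer character of $\chi$, since this is so over each $R_i$. Such a system of residues is attained by a product of units $ae+1-e$, with $a\in R^\times$ and $e\in\Zb[G]$ a primitive idempotent. We may therefore assume that all $\bar x_\chi$ equal $1$. Then $x^{p^k}\to1$. The exponential series shows that $\Det(R)$ contains a neighbourhood of $1$, so the class of $x$ also has $p$-power order.
\end{proof}

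Let $\cA$ be the $p$-adic completion of $\Zb((Z))$. Let $(\cO',\mathfrak m')$ be the valuation ring of a finite extension of $\Zb[1/p]$. Every non-zero $x\in\cA\otimes_{\Zb}\cO'[1/p]$ factors uniquely as
\[
x=\ct(x)\,Z^k\,x^+x^-,\qquad x^+\in1+Z\cO'[[Z]],\quad x^-\in1+Z^{-1}\mathfrak m'\langle Z^{-1}\rangle,
\]
with a constant $\ct(x)$. An invertible analytic function on a circle or annulus factors in the same way, where $x^+$ is invertible on the inner disc and $x^-$ on the outer disc. The two factorizations agree for a bounded function without zeros on $r\le|Z|<1$.

The map $\ct$ is multiplicative and continuous. For radii close to $1$ it is unchanged by the substitution $Z\mapsto(1+Z)^p-1$.

\begin{lemma}\label{birkhoff}
Let $B$ be a finite free $\Zb$-algebra and let $y\in K_1(\cA\otimes B)$. There are $y_0\in K_1(B)$ and $y^-\in K_1(B\langle Z^{-1}\rangle)$ such that $\ct(\det_\chi y)=\det_\chi y_0$ and $(\det_\chi y)^-=\det_\chi y^-$ for every representation $\chi$ of $B[1/p]$.
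\end{lemma}

\begin{proof}
Let $\mathfrak r$ be the radical of $B$. Modulo $\mathfrak r$, the ring $\cA\otimes B$ is a product of matrix rings over $\overline{\mathbb F}_p((Z))$. So its $K_1$ is generated by the units $Ze+1-e$ with $e\in B$ idempotent, by $B[[Z]]^\times$, and by the units congruent to $1$ modulo $\mathfrak r$. By successive approximation modulo the powers of $\mathfrak r$, a unit of the last kind lies in $B[[Z]]^\times\cdot(1+Z^{-1}\mathfrak r\langle Z^{-1}\rangle)$. The assertion is clear for each of the resulting generators.
\end{proof}

\section{The conjecture and its extension to formal groups}

\subsection{The conjecture in coordinates}\label{coordinates}

Let $\rho$ be an Artin representation of $G_{\Qp}$ over $E$, with conductor exponent $a(\rho)$. Let $\alpha$ run through the eigenvalues of Frobenius on its inertia invariants. For $u\in E^\times$ put
\[
\fe(\rho,u)=\tau_{\Qp}(\rho^*)\,u^{a(\rho)}\prod_\alpha\frac{1-u\alpha}{1-(pu\alpha)^{-1}}.
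\]
We call $(\rho,u)$ \emph{generic} if no $u\alpha$ equals $1$ or $p^{-1}$.

For a unit $u$, let $\nr(u)$ be the unramified character with Frobenius value $u$, and let $V(\rho,u)=\rho\otimes\nr(u)(1)$. The conjecture concerns an isomorphism $\delta_V$ from $\det^{-1}R\Gamma(\Qp,V)$ to $\det V$, defined over $\Cp$. By its construction, $\delta_V$ is compatible with direct sums and with extension of coefficients.

In the generic case only $H^1$ is non-zero and the Bloch--Kato exponential is bijective. For bases $z$ of $\det H^1$ and $\omega$ of $\det V$, define $\Reg(z,\omega)$ by
\[
\exp^{-1}(z)=\Reg(z,\omega)\,t^{-\dim\rho}\omega\quad\text{in }B_{\mathrm{dR}}\otimes_E\det V.
\]
The computations of \cite[\S\S3, 5, 6]{BC} say that
\begin{equation}\label{delta}
\delta_V(z)=\det\rho(-1)\,\Reg(z,\omega)\,\fe(\rho,u)^{-1}\,\omega.
\end{equation}
The only non-generic irreducible $V(\rho,u)$ is $E(1)$, and we need no formula for it.

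Let $T=\Ind_{N/\Qp}\Zp(\chi^{\mathrm{nr}})(1)$. Its $\chi$-component is $V(\rho_\chi,u)$, where $\rho_\chi=\Ind_{K/\Qp}V_\chi^*$. Let $z$ and $\omega$ be bases over $\Zp[G]$ of $\det^{-1}R\Gamma(\Qp,T)$ and $\det T$. Then $\CEP$ is the statement $(\delta(z_\chi)/\omega_\chi)_\chi\equiv1$. We recall from \cite[\S6.2]{BC} that $(\det\rho_\chi(-1))_\chi\equiv1$.

\subsection{Witt vectors and formal groups}\label{witt}

Teichm\"uller vectors satisfy $\ell([x])=\sum_jp^{-j}x^{p^j}v^j$. These series are uniformly bounded for $x\in\p_N$. If $x\in p^k\cO_N$ with $k\ge2$, then $\ell([x])$ is congruent to $x$ modulo $p^{k+1}$. Successive approximation therefore gives
\[
p^2\cO_N\langle v\rangle\subseteq\ell(M)\subseteq p^{-c}\cO_N\langle v\rangle
\]
for some $c$. So $M$ is a finitely generated $\Zp\langle v\rangle$-module, it is spanned by the $[x]$, and $M[1/p]=N\langle v\rangle$. The operator $\sF$ sends $\sum y_jv^j$ to $p\sum y_{j+1}v^j$, and $a\in W(\cO_K)$ multiplies $y_j$ by $w_j(a)$.

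Choose $p$-typical coordinate curves $\gamma_1,\dots,\gamma_g$ of $\cF$. By \cite[Kap.~IV]{Zi}, their structure equations give an exact sequence
\[
0\to\widehat W(\mathfrak n)^g\xrightarrow{\ \Theta\ }\widehat W(\mathfrak n)^g\to\cF(\mathfrak n)\to0
\]
for each nilpotent $\cO_K$-algebra $\mathfrak n$. Here $\widehat W$ denotes the Witt vectors of finite support, and $[x]$ in the $i$-th place maps to $\gamma_i(x)$. The limit over $\mathfrak n=\p_N/\p_N^k$ is \eqref{cartier}. The resulting map $\log_\cF\colon N\langle v\rangle^g\to N^g$ kills the image of $\Theta$ and is the identity on constants.

The resolution \eqref{resol} exists by Theorem~\ref{universal}: add a free module of finite rank to $P_0^g$. Any lift of $\Theta$ can be made injective on $Y$ by adding a suitable multiple of a $G$-map $P\to Y$ that restricts to $|G|$ on $Y$.

\subsection{Plan of the proof}

Section~\ref{secbasis} constructs a basis $\eta$ of the determinant of cohomology and proves that it is integral over $\Zb[G]$. Section~\ref{seceps} computes the regulator of $\eta$ and deduces Theorem~\ref{main}(b). Theorem~\ref{universal} is proved in Section~\ref{secuniv}, and Theorem~\ref{main}(a) in Section~\ref{secproof}.

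\section{A basis for the determinant of cohomology}\label{secbasis}

\subsection{The construction}

We work over the Robba ring $\mathbf R$ over $E$ in the variable $Z$, so that $t=\log(1+Z)$. Write $\Gamma=\Zp^\times=\Delta\times(1+p^{m_0}\Zp)$, where $m_0=1$ for odd $p$ and $m_0=2$ for $p=2$. For $m\ge m_0$ put
\[
\gamma_m=\exp(p^m)\in\Gamma,\qquad X_m=\gamma_m-1,\qquad X=X_{m_0},\qquad \nabla=p^{-m}\log(1+X_m).
\]

Let $D$ be a $(\varphi,\Gamma)$-module of rank $n$. Let $C(D)$ be the complex of $\Delta$-coinvariants of $\psi-1\colon D\to D$, placed in degrees $1$ and $2$. We use two results of \cite{KPX}, both valid in affinoid families.
\begin{itemize}
\item[(F1)] The complex $C(D)$ is perfect on the disc $|X|<1$ and compatible with base change. Its fibre at $X=0$ is $R\Gamma(D)$. For \'etale $D$ it is the scalar extension of Iwasawa cohomology (loc.\ cit., \S4.4).
\item[(F2)] On an annulus $r\le|X|<1$, the module $(D^{\psi=0})_\Delta$ is a vector bundle of rank $n$, and $1-\varphi$ identifies $C(D)[1]$ with it (loc.\ cit., Th.~3.1.1 and Prop.~4.3.8).
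\end{itemize}
All radii below lie in $p^{\mathbb Q}$ and are close to $1$. For a closed interval $J$ of radii, $D^J$ denotes the sections of $D$ on $|Z|\in J$. For a tuple $e=(e_i)$ in $D^J$ put $b_m(e)=((1+Z)\varphi^m(e_i))_i$.

\begin{lemma}\label{asymp}
Let $e$ be a basis of $D^J$. For large $m$, the tuple $b_m(e)$ is a basis of $(D^{\psi=0})_\Delta$ on $|X_m|\in J$. If $e'$ is an $n$-tuple with $\wedge e'=h\cdot\wedge e$, then
\[
\wedge b_m(e')=h_m(X_m)\cdot\wedge b_m(e),
\]
where $h_m\to h$ uniformly on $|Z|\in J$.
\end{lemma}

\begin{proof}
The $\Gamma$-module $(D^{J^{1/p^m}})^{\psi=0}$ is induced from the $(1+p^m\Zp)$-module $(1+Z)\varphi^m(D^J)$. Identify the latter with $D^J$. Then $X_m$ acts as
\[
Y_m=(1+Z)^{c_m}\gamma_m-1,\qquad c_m=p^{-m}(\exp(p^m)-1).
\]
We have $c_m\to1$, and $\gamma_m\to1$ in operator norm on both boundary circles. Hence $Y_m^k=Z^k(1+o(1))$ uniformly in $k\in\Z$. The maps $(h_i)\mapsto\sum h_i(Y_m)e_i$ therefore converge in norm to the isomorphism $(h_i)\mapsto\sum h_i(Z)e_i$.

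This proves both assertions for the $\Delta$-coinvariants of $(D^{J^{1/p^m}})^{\psi=0}$. The restriction of the bundle in (F2) maps to this module with dense image and has the same rank, so the two coincide.
\end{proof}

The module $\det D$ has a generator $\omega$ on which $\varphi$ and $\Gamma$ act by scalars, and $\omega$ is unique up to $E^\times$. Write $\varphi\omega=\alpha_D\omega$. Choose a basis $e$ of $D$ and a generator $z$ of $\det^{-1}C(D)$ on the open disc. We define
\begin{equation}\label{eta}
\eta(D,\omega)=\lim_{m\to\infty}\ \alpha_D^{-m}\,\frac{\ct(\wedge b_m(e)/z)}{\ct(\wedge e/\omega)}\;z(0)\ \in\ \det{}^{-1}R\Gamma(D).
\end{equation}
The numerator is computed on a circle $|X_m|=r$, by means of (F2). For $u\in E^\times$ let $D(u)$ be $D$ with $\varphi$ replaced by $u^{-1}\varphi$. For a unit $u$ this is the twist by $\nr(u)$.

\begin{lemma}\label{limit}
The limit \eqref{eta} exists, is non-zero, and does not depend on $e$, $z$ or $r$. It is linear in $\omega$ and multiplicative in direct sums. Moreover $\eta(D(u),\omega)$ is an analytic generator of $\det^{-1}R\Gamma(D(u))$ as $u$ varies in $\mathbb G_m$.
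\end{lemma}

\begin{proof}
For an invertible function $h$ on the disc we have $\ct(h)=h(0)$, so $z$ plays no role. Lemma~\ref{asymp} gives the independence of $e$ and $r$. Take $\wedge e=\omega$. Then $b_{m+1}(e)=b_m(\varphi e)$ and $\wedge\varphi e=\alpha_D\cdot\wedge e$. The circle $|X_{m+1}|=r$ is the circle $|X_m|=r^{1/p}$. By Lemma~\ref{asymp} the ratio of consecutive terms tends to $1$, so the limit exists and is non-zero. Linearity and multiplicativity are clear.

Let $u$ vary in a closed annulus $\mathfrak B$ and let $m$ be large. The line bundle $\det^{-1}C(D(u))$ on $\mathfrak B\times\{|X_m|\le r\}$ is trivialized by $b_m(e)$ on $|X_m|=r$. Glue it to the trivial bundle on the outer disc. The result is a line bundle on $\mathfrak B\times\mathbb P^1$ that is trivial along $\infty$, so it is of the form $\cO(k)$. Thus $z$ can be chosen analytically in $u$ on $|X_m|\le r$, and the $m$-th term of \eqref{eta} is an analytic generator. The ratios of consecutive terms do not depend on $u$.
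\end{proof}

If $D$ comes from a representation $V$, then the line $E\omega$ is identified with $\det V$ after extending scalars to $E\Zb$. So $\eta(V,\omega)$ makes sense for a basis $\omega$ of $\det V$.

\subsection{Integrality}

\begin{prop}\label{integral}
Let $\cO$ be finite and unramified over $\Zp$. Suppose that either
\begin{itemize}
\item[(i)] $B=\cO[G]$ and $T=\Ind_{N/\Qp}(\cO\otimes\nr(u)(1))$ with $u\in\cO^\times$, or
\item[(ii)] $B$ is a reduced commutative finite free $\cO$-algebra and $T$ is a finite free $B$-module with a continuous action of $G_{\Qp}$.
\end{itemize}
Let $z$ and $\omega$ be bases over $B$ of $\det^{-1}R\Gamma(\Qp,T)$ and $\det T$. Then there is $y\in K_1(\Zb\otimes_\cO B)$ such that $\eta(T_\chi,\omega_\chi)=\det_\chi(y)\,z_\chi$ for all irreducible representations $\chi$ of $B\otimes_\cO\Qp^c$.
\end{prop}

\begin{proof}
The group of determinants of $K_1(\Zb\otimes B)$ is closed. So it suffices to treat the three factors in \eqref{eta} separately, for large $m$. The numbers $\alpha_D$ are the determinants of a single Frobenius element acting on $T$, which settles the first factor.

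Let $\cO_Z$ and $\cO_X$ be the $p$-adic completions of $\Zp((Z))$ and $\Zp((X))$. Fontaine's module $D(T)$ is projective over $\cO_Z\otimes B$ and free modulo the radical, so it is free. We recall from \cite{CC} that $D(T)$ is overconvergent, that $H^1_{\mathrm{Iw}}(T)=D(T)^{\psi=1}$, and that the elements of this group are overconvergent. Choose a basis $e$ of $D(T)$ that converges and is a basis on $r\le|Z|<1$. Lift $z$ to a basis of the inverse determinant of Iwasawa cohomology over $B[[X]]$.

\emph{The numerator.} Consider the series in $\cO_Z$ that converge and are bounded by $1$ on $r\le|Z|<1$. Let $\mathcal D$ be the span of $e$ over these series and $B$. It is $Z$-adically complete. For large $m$ we have $(\gamma_m-1)Z^k\mathcal D\subseteq Z^{k+2}\mathcal D$ for all $k\in\Z$. So $Y_m$ acts on the associated graded module as $c_mZ$.

The argument of Lemma~\ref{asymp} now works up to the boundary. It shows that $b_m(e)$ is a basis of $(D(T)^{\psi=0})_\Delta$ over $\cO_X\otimes B$, and also a basis on the whole annulus $r\le|X_m|<1$. An overconvergent vector has the same coordinates in both senses.

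Next, the map
\[
1-\varphi\colon\ \cO_X\otimes_{\Zp[[X]]}D(T)^{\psi=1}\to D(T)^{\psi=0}
\]
is bijective. Indeed, both sides have the same rank over the discrete valuation ring $\cO_X$, and the map is injective modulo $p$ because $D(T/p)^{\varphi=1}$ is finite. Also $\cO_X\otimes H^2_{\mathrm{Iw}}(T)=0$.

Consequently the ratios $\wedge b_m(e)_\chi/z_\chi$ are the determinants of one element of $K_1(\cO_X\otimes B)$. They are bounded near the boundary, and by (F2) they are invertible on $r\le|X_m|<1$ for large $m$. Lemma~\ref{birkhoff} therefore applies to their constant terms.

\emph{The denominator.} The ratios $\wedge e_\chi/\omega_\chi$ are the determinants of the matrix that expresses $e$ in a basis of $T$. They are fixed by $\Gal(\Qp^c/\Qp^{ab})$, because each $\det T_\chi$ is abelian. In case (ii) they thus form a unit of $\cA\otimes B$. In case (i) the matrix has entries in $\cA'[G]$ for a finite unramified extension $\cA'$ of $\cA$, so the ratios lie in $\Det(\cA)$ by Lemma~\ref{descent}. In both cases we conclude by Lemma~\ref{birkhoff}.
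\end{proof}

\subsection{Changing one Hodge--Tate weight}

Let $(\rho,u)$ be generic, with $u\in E^\times$ arbitrary. Let $D_1=D(u)$, where $D$ belongs to $\rho(1)$. Fix a line $Ed_1\subseteq\DdR(D_1)$. For $h\le0$, there is by \cite{Be} a $(\varphi,\Gamma)$-module $D_h\subset D_1[1/t]$ whose lattice $D^+_{\mathrm{dif}}$ is spanned by $t\DdR$ and $t^hd_1$. Its Hodge--Tate weights are $(h,1,\dots,1)$.

By genericity only $H^1(D_h)$ is non-zero. For $h\le0$ there is an exact sequence
\[
0\to\DdR/Ed_1\xrightarrow{\exp}H^1(D_h)\xrightarrow{\exp^*}Ed_1\to0.
\]
Define $\theta\colon\det H^1(D_h)\to\det\DdR$ by $\exp^{-1}$ if $h=1$, and otherwise by
\[
\theta(x\wedge\exp d_2\wedge\dots\wedge\exp d_n)=\exp^*x\wedge d_2\wedge\dots\wedge d_n.
\]

Let $\iota_k$ be the localization map to $D_{\mathrm{dif}}$ at a large level $k$. The element $\varpi(\omega)=t^{-(h+n-1)}\alpha_{D_h}^k\iota_k(\omega)$ is independent of $k$ and gives a basis of $\Qp^c\otimes_E\det\DdR$. We put
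\[
\cE(D_h)=\theta(\eta(D_h,\omega))/\varpi(\omega),\qquad \cE(\rho,u)=\cE(D_1).
\]
In the \'etale case $\alpha^k\iota_k(\omega)$ is just $\omega$, viewed in $B_{\mathrm{dR}}\otimes\det V$. In particular $\cE(\rho,u)=\Reg(\eta,\omega)$ when $u$ is a unit.

\begin{lemma}\label{weights}
\begin{itemize}
\item[(a)] For $h\le0$ we have $\cE(D_h)=\cE(\rho,u)/(-h)!$.
\item[(b)] The function $u\mapsto\cE(\rho,u)$ is meromorphic on $\mathbb G_m$. If $\rho$ has no inertia invariants, it has the form $cu^\nu$ with $\nu\in\Z$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $D=D_h$ and $D'=D_{h+1}$, and take $\omega'=t\omega$. Then $\alpha_{D'}=p\alpha_D$ and $\varpi(\omega')=\varpi(\omega)$. The quotient $D/D'\cong t^h\mathbf R/t^{h+1}\mathbf R$ equals
\[
\varinjlim_{k_0}\prod_{k\ge k_0}t^h\,\Qp(\mu_{p^k})\otimes E,
\]
and $\psi$ acts on it by the normalized traces. Thus $\psi-1$ is surjective on $D/D'$. The $\Delta$-coinvariants of its kernel are the functions on the disc modulo $\nabla-h$. So we may take $z'=(\nabla-h)z$.

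Choose bases with $\wedge e=\omega$ and $\wedge e'=\omega'$, and a circle $|Z|=r$ on which $t$ has no zero. On $|X_m|=r$, Lemma~\ref{asymp} gives
\[
\wedge b_m(e')=p^m\nabla\,(1+o(1))\cdot\wedge b_m(e),\qquad \nabla-h=\nabla\,(1+o(1)).
\]
The factor $p^m$ cancels against $\alpha_{D'}^{-m}/\alpha_D^{-m}$. Hence $\eta(D',\omega')/z'(0)=\eta(D,\omega)/z(0)$.

If $h<0$, the inclusion induces an isomorphism on $H^1$ that commutes with $\exp$ and $\exp^*$. It sends $z'(0)$ to $-hz(0)$, so $\cE(D')=-h\,\cE(D)$.

Let $h=0$. Near $X=0$ write $z=z_1\wedge\dots\wedge z_n$, in such a way that $\nabla z_1,z_2,\dots,z_n$ is a basis of $H^1(C(D'))$. We have $\nabla D\subseteq D'$, and by the theorem in \cite[\S2.2]{IN} the induced map $H^1(D)\to H^1(D')$ is $\exp_{D'}\circ\exp_D^*$. So $\theta(z'(0))=\theta(z(0))$, and $\cE(D')=\cE(D)$.

(b) The exponential of $D_1$ is a connecting map for $D_1\subset t^{-1}D_1$, so it is analytic in $u$. Lemma~\ref{limit} now gives the first claim. If there are no inertia invariants, every $u$ is generic and the function is invertible on $\mathbb G_m$. Such a function is a monomial.
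\end{proof}

\section{Epsilon constants and Galois Gauss sums}\label{seceps}

\subsection{The Lubin--Tate tower}

Let $\pi$ be a uniformizer of $K$, let $\pi^s$ generate the different of $K/\Qp$, and choose $w\in E$ with $w^f=\pi$. Let $\cG$ be the Lubin--Tate group of $\pi$. Fix a generator $\xi=(\xi_k)$ of its Tate module, with period $t_\pi\in B_{\mathrm{dR}}$. Let $\kappa\colon G_K\to U=\cO_K^\times$ be the Lubin--Tate character.

Let $\mathfrak X$ be the smooth rigid curve of locally $K$-analytic characters of $U$ (see \cite{ST}). Its geometric components correspond to the characters of the torsion subgroup of $U$. For $\delta\in\mathfrak X$ put $V_\delta=E(1)\otimes(\delta\circ\kappa)^{-1}$.

Let $\Xi\subset\mathfrak X$ be the set of characters $\delta(a)=\vartheta(a)a^r$ with $\vartheta$ of finite order and $r\ge0$, where we require $r>d$ if $\vartheta=1$. Put $\rho_\vartheta=\Ind_{K/\Qp}(\vartheta\circ\kappa)^{-1}$.

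The character $\kappa$ is crystalline, with $\varphi^f=\pi^{-1}$, and its only non-zero Hodge--Tate weight is $1$, at the identity embedding. Hence for $\delta\in\Xi$ the $(\varphi,\Gamma)$-module of $\Ind V_\delta$ is a module $D_{1-r}$ attached to the generic pair $(\rho_\vartheta,w^{-r})$. With the convention $(-1)!=1$, Lemma~\ref{weights} gives
\begin{equation}\label{shift}
\cE(\Ind V_\delta)=\cE(\rho_\vartheta,w^{-r})/(r-1)!.
\end{equation}

Let $s_1=1,s_2,\dots,s_d$ represent $G_{\Qp}/G_K$. The space $(B_{\mathrm{dR}}\otimes_{\Qp}V_\delta)^{G_K}$ is a sum of $d$ lines, indexed by the embeddings $s_i|_K$. For $y$ in the $i$-th line, define $\langle y\rangle_i\in B_{\mathrm{dR}}$ by applying $s_i$ to the first factor and multiplying. The comparison isomorphism for $\Ind V_\delta$ is diagonal, with these entries.

Define $\lambda\colon H^1(K,V_\delta)\to\Cp$ by $\lambda(x)=t^{1-r}\langle y\rangle_1\bmod t$. Here $y=\exp^*x$ if $r\ge1$, and $y$ is the first component of $\exp^{-1}x$ if $r=0$. A norm-compatible sequence $x$ of units in the fields $K(\xi_k)$ gives classes $x(\delta)\in H^1(K,V_\delta)$.

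\begin{lemma}\label{coleman}
For each such $x$ there is an analytic function $\mu_x$ on $\mathfrak X_{\Cp}$ such that, for all $\delta\in\Xi$,
\[
\lambda(x(\delta))=\frac{\fe(\rho_\vartheta,w^{-r})}{(r-1)!\,\tau_{\Qp}(\Ind_{K/\Qp}1)}\;\mu_x(\delta).
\]
\end{lemma}

\begin{proof}
Let $L(S)$ be the logarithm of the Coleman series of $x$, and let $\partial_\cG=d/d\log_\cG$. Let $\pi^k$ be the conductor of $\vartheta$, but take $k=1$ if $\vartheta=1$. Then
\begin{equation}\label{kato}
\lambda(x(\delta))=\frac{(t_\pi/t)^r\,\pi^{-kr}}{(r-1)!}\sum_{b\in U/U^{(k)}}\vartheta(b)^{-1}(\partial_\cG^rL)([b]\xi_k),
\end{equation}
where $t_\pi/t$ is read in $\Cp$. For $r=0$ this says that $\exp^{-1}$ is the logarithm on units. For $r\ge1$ it is Kato's explicit reciprocity law \cite[Th.~II.2.1.7]{Ka}; see also \cite[Th.~1.1.1]{SV}.

Choose the homomorphism $\cG\to\widehat{\mathbb G}_m$ over $\cO_{\Cp}$ that sends $[a]\xi_k$ to $\psi_K(a\pi^{-k-s})$ for all $a$ and $k$. It has the form $\exp(\Omega\log_\cG S)$. By \cite[Th.~2.3 and 3.6]{ST} there is a locally $K$-analytic distribution $\mu$ on $\cO_K$ with
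\[
L(S)=\int\exp(a\Omega\log_\cG S)\,d\mu(a).
\]
We put $\mu_x(\delta)=\int_U\delta\,d\mu$.

If $\vartheta\ne1$, the sum in \eqref{kato} equals
\[
\Omega^r\int a^r\sum_b\vartheta(b)^{-1}\psi_K(ab\pi^{-k-s})\,d\mu(a)=\Omega^r\,\tau_K(\vartheta\circ\kappa)\,\mu_x(\delta).
\]
If $\vartheta=1$, we use the relation $\sum_{[\pi]y=0}L(S+_\cG y)=L([\pi]S)$. It shows that the sum is $(\pi^r-1)\partial_\cG^rL(0)$ and that $\Omega^r\mu_x(\delta)=(1-\pi^r/q)\,\partial_\cG^rL(0)$.

We claim that $\Omega\,t_\pi/t=\pi^{-s}$ in $\Cp$. Our homomorphism is an element of the Tate module of the dual group $\cG'$, and its Weil pairing with $a\xi$ is $\mathrm{Tr}_{K/\Qp}(a\pi^{-s})$. Take $d\log$ of the Weil pairing, as in \cite[\S5]{Fo}. This expresses the trace as $a\Omega\,t_\pi/t$ plus a linear function of the Hodge--Tate image of $a\xi$ in $\omega_{\cG'}\otimes\Cp$. On that space $\cO_K$ acts through the embeddings other than the identity. The claim follows from the linear independence of embeddings.

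Finally, $a(\rho_\vartheta)$ equals $f(k+s)$ for $\vartheta\ne1$ and $fs$ for $\vartheta=1$. Inductivity in degree zero gives $\tau_{\Qp}(\rho_\vartheta^*)=\tau_K(\vartheta\circ\kappa)\,\tau_{\Qp}(\Ind1)$. Substituting all this in \eqref{kato} proves the lemma.
\end{proof}

\subsection{The regulator of $\eta$}

\begin{prop}\label{exact}
There is a constant $C$ such that $\cE(\rho,u)=C^{\dim\rho}\,\fe(\rho,u)$ for all generic $(\rho,u)$.
\end{prop}

\begin{proof}
Put $\beta=\cE/\fe$. It is multiplicative in $\rho$, and $\beta(\rho\otimes\nr(\zeta),u)=\beta(\rho,\zeta u)$ for roots of unity $\zeta$. We first show that $\beta(\rho_\vartheta,w^{-r})$ is interpolated by a meromorphic function of $\delta$.

Fix finitely many non-trivial characters $\vartheta_j$ of finite order, with at least one on each component of $\mathfrak X$. Choose an affinoid $\mathrm{Sp}\,\mathcal B\subset\mathfrak X$ that contains all the characters $a^r$ and $\vartheta_ja^r$, and that meets each component in a geometrically connected set. Let $\boldsymbol\delta\colon G_K\to\mathcal B^\times$ be the universal character composed with $\kappa$.

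\emph{Step 1: $\eta$ is analytic in $\delta$.} Let $z$ be a basis of the inverse determinant of cohomology of the universal twist over $\Zp[[U]]$. Apply Proposition~\ref{integral}(ii) to the images of $\Zp[[U]]$ under finite sets of characters in $\Xi$. The resulting units are unique, hence compatible. So $\eta(\Ind V_\delta,\omega)=y(\delta)z(\delta)$ on $\Xi$ for a single $y\in\Zb[[U]]^\times$. Here $\omega$ is given by the $s_i$.

\emph{Step 2: analytic classes.} For $i\ge2$, the $G_K$-invariants of $\Cp\widehat\otimes_{K,s_i}\mathcal B(\boldsymbol\delta^{-1})$ form an invertible $\mathcal B$-module, compatibly with specialization. To see this, note that $\boldsymbol\delta=\exp(b\log\kappa)$ on an open subgroup, for some $b\in\mathcal B$. Under an embedding other than the identity, $\log\kappa$ is the coboundary of an element $c\in\Cp$ \cite[Ch.~III, App.]{Se2}. After shrinking the subgroup we may subtract a close algebraic approximation from $c$. Then $\exp(c\otimes b)$ converges and trivializes the action, and Galois descent gives the assertion.

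Choose invariants $p_2,\dots,p_d$ that do not vanish at any $\vartheta_j$. Tensor the sequence
\[
0\to\Qp(1)\to(B^+_{\mathrm{cris}})^{\varphi=p}\to\Cp\to0
\]
with $\mathcal B(\boldsymbol\delta^{-1})$. The connecting map sends $p_i$ to a class $x_i$, which specializes to $\exp(p_i/t)$ at each point of $\Xi$.

Choose also a sequence $x$ of units with $\lambda(x(\vartheta_j))\ne0$ for all $j$. This is possible because the classes $x(\vartheta)$ span $H^1(K,V_\vartheta)$ for $\vartheta\neq1$. Indeed, $U$ acts trivially on $H^2_{\mathrm{Iw}}(\Zp(1))=\Zp$ and on the quotient of $H^1_{\mathrm{Iw}}(\Zp(1))$ by the units.

Galois cohomology commutes with the base change from $\Zp[[U]]$ to $\mathcal B$ \cite[\S1]{Po}. So by Step~1 we can write
\[
x\wedge x_2\wedge\dots\wedge x_d=\Phi\cdot\eta,
\]
where $\Phi$ is meromorphic, and regular at the points of $\Xi$. Apply $\theta$ and divide by $\varpi(\omega)$. The left side becomes $\lambda(x(\delta))\prod_{i\ge2}\langle p_i\rangle_i$. By \eqref{shift} and Lemma~\ref{coleman},
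\begin{equation}\label{interp}
\beta(\rho_\vartheta,w^{-r})\,\Phi(\delta)=\Psi(\delta),\qquad
\Psi=\tau_{\Qp}(\Ind1)^{-1}\,\mu_x\prod_{i\ge2}\langle p_i\rangle_i.
\end{equation}
The function $\Psi$ is analytic and non-zero at each $\vartheta_j$. So $\Phi$ and $\Psi$ have only finitely many zeros.

\emph{Step 3: the function is constant.} By Lemma~\ref{weights}(b), $\beta(\rho_{\vartheta_j},u)=c_ju^{\nu_j}$. Choose $r_0$ with $\Phi(\vartheta_ja^{r_0})\neq0$, and put $r_k=r_0+(q-1)p^k$. Then $\vartheta_ja^{r_k}\to\vartheta_ja^{r_0}$. By \eqref{interp} the numbers $w^{-r_k\nu_j}$ have a non-zero limit, so $\nu_j=0$.

As $r$ varies, the characters $\vartheta_ja^r$ meet every component infinitely often. Therefore $\Psi=c_j\Phi$ identically. In particular all the $c_j$ are equal.

The $\vartheta_j$ were arbitrary, and every ramified character $\phi$ of $G_K$ of finite order is an unramified twist of some $(\vartheta\circ\kappa)^{-1}$. So $\beta(\Ind\phi,u)$ is a constant $C_K$ for all such $\phi$. This constant does not depend on $\pi$.

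By \eqref{interp} we also have $\beta(\Ind1,w^{-r})=C_K$ for almost all $r$. Letting $\pi$ vary, we find that the meromorphic function $\beta(\Ind1,u)$ takes the value $C_K$ uncountably often. So it is constant. Hence $\beta(\Ind\phi,u)=C_K$ for all $\phi$ of finite order.

\emph{Step 4.} By Brauer induction in degree zero, $\rho-\dim\rho\cdot1$ is an integral combination of representations $\Ind_{K/\Qp}(\phi-1)$, for various $K$. Thus $\beta(\rho,u)=C_{\Qp}^{\dim\rho}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
By Proposition~\ref{integral}(i) we may test the conjecture on $\eta$ in place of $z$. Define $c_0$ by $\delta_{E(1)}(\eta)=Cc_0\,\omega$. By \eqref{delta} and Proposition~\ref{exact}, $\CEP$ is equivalent to
\[
\big(C^{d\chi(1)}c_0^{\,m_\chi}\big)_\chi\equiv1,
\]
where $m_\chi$ is the multiplicity of $E(1)$ in $V(\rho_\chi,u)$.

The conjecture is known for $u=1$ and the unramified extension of $\Qp$ of degree $p^k$, by \cite{Br} and \cite[\S7.1]{BC}. In that case it says that $C+C(c_0-1)p^{-k}\sum_{\sigma\in G}\sigma$ is a unit of $\Zb[G]$. Since $k$ is arbitrary, $c_0=1$ and $C\in\Zb^\times$. The displayed relation therefore holds for all $N/K$ and all $u$.
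\end{proof}

Since $C\in\Zb^\times$, the same two propositions show that
\begin{equation}\label{regcong}
(\Reg(z_\chi,\omega_\chi))_\chi\equiv(\fe(\rho_\chi,u))_\chi
\end{equation}
in the situation of Proposition~\ref{integral}(i), whenever all the pairs $(\rho_\chi,u)$ are generic.

\section{The universal unramified twist}\label{secuniv}

In this section $\zeta$ denotes a root of unity of order prime to $p$. We put $\cO=\Zp[\zeta]$ and $T_\zeta=\cO\otimes\nr(\zeta^{-1})(1)$.

\begin{lemma}\label{fibres}
For almost all $\zeta$, the module $(M\otimes\cO)/(v-\zeta)$ is projective over $\cO[G]$ and isomorphic to $H^1(N,T_\zeta)=R\Gamma(N,T_\zeta)[1]$. Under this isomorphism, evaluation of $\ell$ at $\zeta$ corresponds to $t\cdot\exp^{-1}$, up to a unit of $\Zb$.
\end{lemma}

\begin{proof}
The module $p^{-c}\cO_N\langle v\rangle/\ell(M)$ has finitely many associated primes. So for almost all $\zeta$, evaluation embeds $(M\otimes\cO)/(v-\zeta)$ in $N\otimes\cO$. The image is spanned by the elements $\sum_jp^{-j}x^{p^j}\zeta^j$ with $x\in\p_N$.

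Let $L/\Qp$ be unramified, of degree equal to the order of $\zeta$, with Frobenius $\sigma$. Then $H^1(N,T_\zeta)$ is the part of $\widehat{(N\otimes L)^\times}\otimes\cO$ on which $\sigma$ acts as $\zeta$. Assume that $\zeta^{(p-1)f|G|}\neq1$. Then the other cohomology groups vanish, and neither valuations nor roots of unity contribute. So $H^1$ is perfect and torsion-free, hence projective, and the logarithm is injective on it.

The principal units of $N\otimes L$ are generated by the Artin--Hasse exponentials of the elements $x\otimes a$, with $x\in\p_N$ and $a\in L$ a Teichm\"uller representative. Their logarithms are $\sum_jp^{-j}x^{p^j}\otimes\sigma^j(a)$. The $\zeta$-eigenspace of $\cO_L\otimes\cO$ is free of rank one, and a generator maps to a unit of $\Zb$. Projecting to this eigenspace, we obtain the same span as above.
\end{proof}

Let $k$ be the residue field of $K$. We regard $A=W(k)$ as a subring of $W(\cO_K)$, with ghost components $w_j(a)=\sigma^j(a)$. Then $\sV a=\sigma^{-1}(a)\sV$ for $a\in A$.

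\begin{lemma}\label{P0}
There is a free $A[G]$-submodule $L_0\subset M$ of rank $d/f$ such that the completion $P_0$ of $\bigoplus_{j\ge0}\sV^jL_0$ embeds in $M$ with finitely generated quotient over $\Zp$.
\end{lemma}

\begin{proof}
For each subgroup of $G$, the Tate cohomology groups of $M$ are finitely generated over $(\Z/|G|)[v]$. By Lemma~\ref{fibres}, some $v-\zeta$ acts bijectively on them after extending scalars to $\cO$. So they are finite.

The localization of $M$ at the prime $(p)$ of $\Zp\langle v^f\rangle$ is therefore cohomologically trivial, hence projective over the group ring. It is free, by Swan's theorem and the normal basis theorem. Let $\overline M$ be its reduction modulo $p$. It is free of rank $df$ over $\mathbb F_p(v^f)[G]$.

The field $k$ and the operator $\sV$ generate a central simple algebra $\mathbb D$ of dimension $f^2$ over $\mathbb F_p(v^f)$, which acts on $\overline M$. As $\mathbb D[G]$-modules,
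\[
\overline M^{\,f^2}\cong\mathbb D\otimes_{\mathbb F_p(v^f)}\overline M\cong\mathbb D[G]^{df}.
\]
By the Krull--Schmidt theorem, $\overline M$ is free of rank $d/f$ over $\mathbb D[G]$. Choose a basis that comes from $M$, and let $L_0$ be its span over $A[G]$. Modulo $p$, the map $P_0\to M$ is injective with finite cokernel. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
The module $P_0$ of Lemma~\ref{P0} is free over $\Zp\langle v\rangle[G]$, which proves the existence. Now let $P_0$ and $\mathbf m$ be arbitrary. Since $M[1/p]=N\langle v\rangle$, the resolvent $\Res_\chi(\ell(\mathbf m))$ generates the characteristic ideal of $Q_\chi$. So $\cR_\chi$ is a unit of $E\langle v\rangle$.

Let $R$ be the $p$-adic completion of $\Zb[v,1/h]$, where $h=v(v^{f|G|}-1)\det(v-\sV\mid Q[1/p])$. Put
\[
x_\chi=\Res_\chi(\ell(\mathbf m))\big/\fe(\rho_\chi,v^{-1}).
\]
For almost all $\zeta$, the tuple $\mathbf m$ specializes to a basis of $(M\otimes\cO)/(v-\zeta)$. Then $x(\zeta)\in\Det(\Zb)$ by Lemma~\ref{fibres} and \eqref{regcong}. In particular $x$ is Galois invariant over $\Zb[1/p]$, so it is a central unit of $R[1/p][G]$. Apply Lemma~\ref{descent} to the Frobenius lift $v\mapsto v^p$ and the evaluations at these $\zeta$. It gives $x\in\Det(R)$.

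Now embed $R$ in $\cA$ by $v=Z^{-1}$. With determinants taken on $V_\chi^I$, we have
\[
\fe(\rho_\chi,Z)=\tau^\flat_\chi\,Z^{a(\rho_\chi)+f\dim V_\chi^I}\,\frac{\det(1-Z^fF^{-1})}{\det(1-qZ^fF^{-1})}.
\]
Also $\det(v-\sV\mid Q_\chi)$ is a power of $Z$ times an element of $1+Z\cO_E[Z]$. Therefore
\[
\ct(x_\chi)=\cR_\chi(0)/\tau^\flat_\chi,\qquad x_\chi^-=\cR_\chi(v)/\cR_\chi(0).
\]
Lemma~\ref{birkhoff} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}(a)}\label{secproof}

We express $C_{N/K}(\cF)$ as a Fredholm determinant in the sense of \cite{Se1}. This will allow us to replace $\Theta$ by a polynomial in $\sV$. Put $\Lambda=\Zp[G]$. A subscript $E$ denotes extension of scalars, and we identify $N_E$ with $\Lambda_E^d$ through $\Sigma$.

Say that a $\Lambda$-endomorphism $\Theta$ of $M^g$ has \emph{degree $n$} if its matrix in the coordinates $y_j$ of $N\langle v\rangle^g$ has blocks $\Theta_{ij}$ over $\cO_K$, with $\Theta_{j+n,j}=(-1)^n$ and $\Theta_{ij}=0$ for $i>j+n$. The operator in \eqref{cartier} has degree $1$.

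Deleting the first $n$ rows leaves, up to sign, a unipotent upper triangular matrix with integral entries. Such a matrix is invertible on null sequences. So $\Theta$ and the inclusion of the first $n$ coordinates define an isomorphism
\[
\Phi_\Theta\colon M_E^g\oplus\Lambda_E^{dgn}\to M^g_E.
\]

Take a resolution \eqref{resol} and a splitting $P_E=M_E^g\oplus Y_E$. Extend $\Phi_\Theta$ by the identity on $Y_E$ and on any further summand of finite rank. Call $\Theta$ \emph{admissible} if, for some $a$, there is a $\Lambda$-isomorphism
\[
\Psi\colon P\oplus\Lambda^{dgn+a}\to P\oplus\Lambda^a
\]
that differs from $\Phi_\Theta$ by a compact operator. In that case we put
\[
r(\Theta)=\big(\det\nolimits_\chi(\Phi_\Theta^{-1}\Psi)\big)_\chi\quad\text{modulo }\Det(\Zp).
\]

\begin{lemma}\label{fredholm}
\begin{itemize}
\item[(a)] The class $r(\Theta)$ is independent of the choices. The operator in \eqref{cartier} is admissible, and $\partial(r(\Theta))=C_{N/K}(\cF)$.
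\item[(b)] If $\Theta$ and $\Theta'$ are admissible, then so is $\Theta\Theta'$, and $r(\Theta\Theta')=r(\Theta)r(\Theta')$.
\item[(c)] Let $\Theta$ be admissible and let $\Theta'$ have the same degree. Suppose that $\Theta'-\Theta$ is either compact or sufficiently small. Then $\Theta'$ is admissible and $r(\Theta')=r(\Theta)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Two choices of $\Psi$ differ by a $\Lambda$-automorphism of the form $1+\text{compact}$. By truncation, its determinant is a limit of determinants of invertible finite matrices over $\Lambda$. So it lies in $\Det(\Zp)$. A change of splitting only introduces unipotent operators that differ from $1$ by an operator of finite rank. Any two resolutions become isomorphic after adding finitely generated projective modules to $Y$ and $P$, and such an addition does not affect $r(\Theta)$.

For the operator in \eqref{cartier}, choose a resolution $0\to\Lambda^a\to\Lambda^{dg+a}\to H\to0$. Together with $\tilde\Theta$ it gives a surjection $P\oplus\Lambda^{dg+a}\to P$ with kernel $\Lambda^a$. Adding a retraction onto this kernel, we obtain $\Psi$.

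Let $\tilde\Phi$ be defined like $\Phi_\Theta$, but with $\tilde\Theta$ in place of $\Theta\oplus1$. Then $\det(\Phi_\Theta^{-1}\tilde\Phi)=\det(\tilde\Theta\mid Y_E)$. Over $E$ we may replace the retraction by one that vanishes on $P$, without changing the determinant. Then $\tilde\Phi^{-1}\Psi$ is the identity on $P_E$. On the quotient it induces the isomorphism $\Lambda_E^{dg+a}\to H_E\oplus\Lambda_E^a$, followed by $\log_\cF$ (see \S\ref{witt}). The determinant of this map represents $[H,\log_\cF,\Zp[\Sigma]^g]$.

(b) Compose the two maps $\Psi$. The composite of $\Phi_\Theta$ and $\Phi_{\Theta'}$ differs from $\Phi_{\Theta\Theta'}$ by a finite block triangular matrix with diagonal blocks $\pm1$.

(c) In the compact case we keep $\Psi$. Modulo the finite summand, on which it is the identity, $\Phi_\Theta^{-1}\Phi_{\Theta'}$ is $1$ plus a compact, strictly upper triangular operator. So its determinant is $1$.

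In the other case we add to $\Psi$ a small lift of $\Theta'-\Theta$. The Fredholm determinant is continuous, so it changes by a central unit of $\Qp[G]$ that is close to $1$. Such a unit lies in $\Det(\Zp)$.
\end{proof}

\begin{lemma}\label{poly}
Let $\Theta$ be a polynomial in $\sV$ with leading term $(-\sV)^n$, whose coefficients are $g\times g$ matrices over $A$. Then $\Theta$ is admissible and $r(\Theta)\equiv(\tau^\flat)^{gn}$.
\end{lemma}

\begin{proof}
Take $L_0$ and $P_0$ from Lemma~\ref{P0}, and let $\mathbf m$ be a $\Lambda$-basis of $L_0$. Division with remainder gives
\[
P_0^g=\Theta P_0^g\oplus\bigoplus_{j<n}\sV^jL_0^g.
\]
This provides $\Psi$, so $\Theta$ is admissible. By Lemma~\ref{fredholm}(c) we may add a small scalar and assume that $\Theta$ is bijective on $Q_E^g$. Then
\begin{equation}\label{finite}
r(\Theta)_\chi=\Res_\chi(\Theta)\big/\det(\Theta\mid Q_\chi^g),
\end{equation}
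where $\Res_\chi(\Theta)$ is the determinant of $\bigoplus_{j<n}\sV^jL_0^g\to M^g_E/\Theta M_E^g\cong N_E^{gn}$.

Write $\Theta=(-1)^n(\sV^n+\sum_{j<n}\sV^jb_j)$. Let $c$ be the companion matrix, given by $(cx)_j=x_{j-1}-b_jx_{n-1}$ with $x_{-1}=0$. The map $(x_j)\mapsto\sum\sV^jx_j$ identifies the cokernels of $c-\sV$ and $\Theta$, compatibly with the bases. The two operators also have the same determinant on $Q_\chi$. So it suffices to treat $c-\sV$, for a matrix $c$ over $A$ of size $h=gn$.

Let $c$ now vary over the matrices with entries in $A\otimes\cO_E=\cO_E^f$. The numerator and denominator of \eqref{finite} are analytic in $c$. For $a\in\mathrm{GL}_h(A\otimes\cO_E)$, their ratio is unchanged when $c-\sV$ is replaced by
\[
\sigma^{-1}(a)(c-\sV)a^{-1}=\sigma^{-1}(a)ca^{-1}-\sV.
\]
For the numerator this holds because $L_0[1/p]$ and $N$ are isomorphic $A[G]$-modules. For the denominator we need the character of the $A[G]$-module $Q[1/p]$ to be $\sigma$-invariant. This follows from the snake lemma for $\sV$, whose cokernels on $P_0[1/p]$ and $M[1/p]$ are the two isomorphic modules just mentioned.

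Under such a replacement, the twisted norm $\mathrm Nc=\sigma^{1-f}(c)\cdots\sigma^{-1}(c)\,c$ is conjugated by $a$. We view $\mathrm Nc$ as a matrix over $\cO_E$ through the first factor. For $c=\mathrm{diag}(v_1,\dots,v_h)$ with $v_i\in\cO_E$, the ratio in \eqref{finite} is $\prod_i\cR_\chi(v_i)$.

The case $h=1$ shows that $\cR(v)=\widetilde\cR(v^f)$ for a power series $\widetilde\cR$. A non-empty open set of matrices $c$ can be brought to the above diagonal form: take those near a diagonal matrix of units whose $f$-th powers have distinct residues. By analytic continuation, the ratio equals $\det\widetilde\cR_\chi(\mathrm Nc)$ wherever it is defined.

By Theorem~\ref{universal} and Lemma~\ref{descent}, applied to $\Zb\langle v^f\rangle\to\cA$, we have $\cR/\tau^\flat\in\Det(\Zb\langle v^f\rangle)$. For $c$ with entries in $A$, substitute $\mathrm Nc$ for $v^f$. This is a ring homomorphism from $\Zb\langle v^f\rangle[G]$ to the $h\times h$ matrices over $\Zb[G]$. It gives $r(c-\sV)\equiv(\tau^\flat)^h$.
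\end{proof}

We can now finish the proof. Let $\Theta=\sum_ja_j\sF^j-\sV$ be as in \eqref{cartier}. The operators $\sF^j$ tend to $0$ in norm, so by Lemma~\ref{fredholm}(c) we may discard the terms with $j>n$, for some $n$.

Let $\bar a_j$ be the image of $a_j$ under $W(\cO_K)\to W(k)=A$. The ghost components of $a_j-\bar a_j$ tend to $0$, so this difference acts by a compact operator. Hence
\[
r(\Theta)=r(\Theta_1),\qquad\Theta_1=\sum_{j\le n}\bar a_j\sF^j-\sV.
\]
Since $\sF\sV=p$, the product $\Theta_1(-\sV)^n$ is a polynomial in $\sV$ over $A$ with leading term $(-\sV)^{n+1}$. Lemmas~\ref{fredholm}(b) and \ref{poly} give
\[
r(\Theta)=r(\Theta_1(-\sV)^n)\,r((-\sV)^n)^{-1}\equiv(\tau^\flat)^{g(n+1)-gn}=(\tau^\flat)^g.
\]
By Lemma~\ref{fredholm}(a), this is Theorem~\ref{main}(a). \qed

\end{document}
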